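\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\ep}{\epsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\calC}{{\mathcal C}}
\newcommand{\calE}{{\mathcal E}}
\newcommand{\calH}{{\mathcal H}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\calP}{{\mathcal P}}
\newcommand{\chara}{{\mathbf 1}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\av}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Vortex density dynamics]{Vortex density dynamics for 3d superfluids:\\ derivation of the Hall-Vinen-Bekarevich-Khalatnikov equations}
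\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the law of motion of a dense array of curved vortex lines from the Gross-Pitaevsky equation in a periodic box in 3 dimensions. When the number of lines is of order $|\log\ep|$, the limit is the zero-temperature Hall-Vinen-Bekarevich-Khalatnikov system, that is, the Euler equations with vortex tension. Its Hamiltonian is the vortex density functional of Baldo, Jerrard, Orlandi and Soner. Convergence holds for all data with the correct leading-order energy, as long as the limiting flow is regular, and it extends to dilute arrays. We construct regular flows from arbitrarily large deformations of a columnar array, and we show that arbitrary data of bounded energy lead to global generalized solutions. The main ingredient is an estimate of the stress carried by the vortices that is linear in the energy excess.
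\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the motion of a superfluid that contains a large number of curved vortex lines, in the limit where the radius $\ep$ of the vortex cores tends to zero.

The energy of such a configuration is well understood. Baldo, Jerrard, Orlandi and Soner \cite{BJOS1,BJOS2} proved that when there are about $|\log\ep|$ lines, the Ginzburg-Landau and Gross-Pitaevsky energies $\Gamma$-converge to vortex density functionals modelled on $\frac12\int|v|^2+|\curl v|$, and they used these functionals to describe ground states. The first term is the kinetic energy of the mean flow, and the second measures the total length of the lines.

The Hamiltonian flow of this functional has been known to physicists for much longer. It is the zero-temperature form of the Hall-Vinen-Bekarevich-Khalatnikov (HVBK) equations \cite{HV,Hall,BK,Holm}, the standard continuum model of a rotating superfluid. It differs from the Euler equations by a force, the {\em vortex tension}, that resists the bending of the lines. The model was introduced on phenomenological grounds, and we know of no rigorous derivation of the tension term.

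We derive the HVBK system, tension included, from the Gross-Pitaevsky equation. Our hypotheses on the wave functions concern only their current and their energy at time zero. We also prove a local existence theorem for the limiting system, so that for a large class of vortex arrays the convergence is unconditional.

\subsection{the Gross-Pitaevsky equation}

Let $\T^d=\R^d/\Z^d$ and $\ell=|\log\ep|$. We fix $b\in\R^3$, which represents the rotation and may be zero, and numbers $N=N_\ep$, which measure the number of vortex lines, such that
\begin{equation}\label{regime}
N\to\infty,\qquad N/\ell\to\lambda\in\{0,1\},\qquad Nb\in2\pi\Z^3 .
\end{equation}
The case $\lambda=1$ is the critical regime of \cite{BJOS1,BJOS2}. Any other finite positive limit reduces to it by rescaling $N$ and $b$. The case $\lambda=0$ describes dilute arrays.

Let $A(x)=\frac N2\,b\times x$ and $\nabla_A=\nabla-iA$. In the rotating frame, with the centrifugal force balanced by the trap, the wave function solves
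\begin{equation}\label{GP}
2i\ell\,\partial_tu+\nabla_A\cdot\nabla_Au+\ep^{-2}(1-|u|^2)u=0 .
\end{equation}
We impose the periodicity conditions $u(x+e_k)=e^{iA(e_k)\cdot x}u(x)$, $k=1,2,3$, which are consistent by \eqref{regime}. The energy is
\[
E_\ep(u)=\int_{\T^3}e_{\ep,A}(u),\qquad e_{\ep,A}(u)=\frac12|\nabla_Au|^2+\frac1{4\ep^2}(1-|u|^2)^2 .
\]
By a {\em solution} we mean a distributional solution on $\R^3\times[0,\infty)$ that is weakly continuous in time with values in $H^1_{loc}$, obeys the periodicity conditions, and satisfies $E_\ep(u(t))\le E_\ep(u(0))$. The Galerkin method gives one for all data of finite energy.

We write $(z,z')=\operatorname{Re}\bar zz'$ and $j_Au=(iu,\nabla_Au)$. The velocity, vorticity and stress of a solution $u_\ep$ are the periodic quantities
\[
v_\ep=\frac{j_Au_\ep}N,\qquad\omega_\ep=\curl v_\ep+b,\qquad T_\ep=\frac{\nabla_Au_\ep\otimes\nabla_Au_\ep}{N\ell},
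\]
where the tensor product is the symmetric matrix with entries $(\partial_{A,k}u_\ep,\partial_{A,l}u_\ep)$.

\subsection{the HVBK system}

The limiting system is
\begin{equation}\label{HVBK}
\begin{gathered}
\partial_tv+\lambda(v\cdot\nabla v+b\times v)+\nabla p=\tfrac12\,\omega\cdot\nabla\tau,\qquad\dv v=0,\\
\omega=\curl v+b=|\omega|\tau,\qquad|\tau|=1 .
\end{gathered}
\end{equation}
The right-hand side is the tension. If we set
\[
V=\lambda v+\tfrac12\curl\tau,\qquad S=\tfrac12(\nabla V+\nabla V^T),
\]
then the first equation says that $\partial_tv+\omega\times V$ is a gradient. So the vortex lines are transported by $V$: each moves with the velocity $\lambda v$ plus one half of its binormal curvature. The Hamiltonian is
\[
H(v)=\frac12\int_{\T^3}\lambda|v|^2+|\curl v+b| .
\]
For $\lambda=1$ this is, up to a constant, the functional $\mathcal G$ of \cite{BJOS2} with $\rho\equiv1$ and $\Phi=\frac12b\times x$, written in terms of the velocity relative to the rotating frame. The condition $V\times\omega=0$ for the lines to be at rest is the curvature equation found in \cite{BJOS1} for minimizers.

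A {\em regular solution} on $[0,t_*]$ is a pair $(v,\tau)$ of class $C^3(\T^3\times[0,t_*])$ that satisfies \eqref{HVBK} and
\begin{equation}\label{taueq}
\partial_t\tau+V\cdot\nabla\tau=\tau\cdot\nabla V-(S\tau\cdot\tau)\tau .
\end{equation}
Wherever $\omega\ne0$, \eqref{taueq} follows from $\partial_t\omega=\curl(V\times\omega)$. Thus every smooth solution of \eqref{HVBK} with nonvanishing vorticity is regular. The definition also allows regions free of vortices.

\subsubsection{results: regular flows}

Our main result is the following.

\begin{theorem}\label{thm:main}
Assume \eqref{regime}, and let $(v,\tau)$ be a regular solution on $[0,t_*]$. Let $u_\ep$ be solutions of \eqref{GP} such that
\begin{equation}\label{prepared}
v_\ep(0)\to v(0)\ \mbox{ as distributions},\qquad\limsup_{\ep\to0}\frac{E_\ep(u_\ep(0))}{N\ell}\le H(v(0)).
\end{equation}
Then $\omega_\ep(t)\to\omega(t)$ as distributions, uniformly for $t\in[0,t_*]$, and
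\begin{equation}\label{stresslimit}
T_\ep\rightharpoonup\lambda\,v\otimes v+\tfrac12|\omega|(\Id-\tau\otimes\tau)\qquad\mbox{as measures on }\T^3\times[0,t_*].
\end{equation}
If $\lambda=1$, then moreover $v_\ep\to v$ strongly in $L^1(\T^3\times(0,t_*))$.
\end{theorem}

Condition \eqref{prepared} says that the data form a recovery sequence for the $\Gamma$-limit. It allows an energy error $o(N\ell)$, which may pay for an unbounded number of extra vortex loops, and it does not require the lines to be smooth or separated. Our second result shows that the hypotheses can be met for any smooth deformation of an array of straight lines.

\begin{theorem}\label{thm:exist}
Let $\Psi$ be a smooth volume-preserving diffeomorphism of $\T^3=\T^2\times\T$ that is homotopic to the identity, and let $\theta\in C^\infty(\T^2)$ be nonnegative and not identically zero. Define $\omega_0$ and $b$ by
\[
\omega_0(\Psi(a,s))=\theta(a)\,\partial_s\Psi(a,s),\qquad b=\Big(\int_{\T^2}\theta\Big)e_3,
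\]
and let $v_0$ be the divergence-free field of mean zero with $\curl v_0+b=\omega_0$. Then:

{\rm (i)} For $\lambda\in\{0,1\}$ there exist $t_*>0$ and a regular solution on $[0,t_*]$ with $v(0)=v_0$.

{\rm (ii)} For any $N$ as in \eqref{regime} there exist initial data satisfying \eqref{prepared}.
\end{theorem}

Explicit solutions that are regular for all time are given in Section \ref{S:remarks}.

\subsubsection{results: arbitrary data}

Up to a gradient, the tension equals $-\dv\Sigma(\omega)$, where
\[
\Sigma(\omega)=\frac12\Big(|\omega|\,\Id-\frac{\omega\otimes\omega}{|\omega|}\Big).
\]
The derivative of $\Sigma$ at a unit vector $\xi$ is the linear map
\[
L_\xi\,\omega=\tfrac12\big[(\xi\cdot\omega)(\Id+\xi\otimes\xi)-\xi\otimes\omega-\omega\otimes\xi\big],\qquad\tr L_\xi\,\omega=\xi\cdot\omega .
\]
We deduce Theorem \ref{thm:main} from the next result, which holds for all time and needs no preparation of the data. We write $\|\cdot\|$ for the operator norm of a matrix.

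\begin{theorem}\label{thm:global}
Assume \eqref{regime}, and let $u_\ep$ be solutions with $E_\ep(u_\ep(0))/(N\ell)\to E_0<\infty$. After passing to a subsequence, there exist a divergence-free field $\bar v(t)$, weakly continuous in $t\ge0$, and positive semidefinite matrix-valued measures $R_t$, with the following properties.

{\rm (i)} $\bar\omega_t=\curl\bar v(t)+b$ is a measure of uniformly bounded mass, and $\omega_\ep(t)\to\bar\omega_t$ as distributions, locally uniformly in $t$. If $\lambda=1$, the divergence-free part of $v_\ep(t)$ converges to $\bar v(t)\in L^2$ in the same sense. Also $T_\ep\rightharpoonup\lambda\bar v\otimes\bar v+R_t\,dt$.

{\rm (ii)} For every divergence-free $Z\in C^1$ and every $t\ge0$,
\begin{equation}\label{weak}
\int Z\cdot\bar v\,\Big|_0^t=\int_0^t\!\!\int\partial_tZ\cdot\bar v+\nabla Z:(\lambda\bar v\otimes\bar v+R)-\lambda Z\cdot(b\times\bar v).
\end{equation}

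{\rm (iii)} For a.e. $t$, we have $\frac12\int\lambda|\bar v(t)|^2+\tr R_t\le E_0$, and
\begin{equation}\label{key}
\|R_t-L_\xi\,\bar\omega_t\|\le\tr R_t-\xi\cdot\bar\omega_t\qquad\mbox{as measures, for every }\xi\in S^2 .
\end{equation}
\end{theorem}

\begin{remark}
The substance of the theorem is \eqref{key}. Choosing for $\xi$ the direction of $\bar\omega$ gives
\[
\|R-\Sigma(\bar\omega)\|\le\tr R-|\bar\omega| .
\]
So the error in the HVBK system is bounded {\em linearly} by the energy that is not accounted for by $H(\bar v)$. This is what makes a Gronwall argument possible.
\end{remark}

\begin{remark}\label{rem:ellipse}
No estimate of this kind follows from energy bounds alone. If $U_\ep$ is the standard planar vortex, the elliptical vortex line $U_\ep(\kappa x_1,x_2/\kappa)$ has stress $\frac12\operatorname{diag}(\kappa^2,\kappa^{-2},0)$ per unit vorticity. For $\kappa$ near $1$ its energy excess is of order $(\kappa-1)^2$, while the error in the stress is of order $|\kappa-1|$.
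\end{remark}

The proof of \eqref{key} has two parts. First we show that the conservation of momentum forbids elliptical cores when the number of lines is bounded (Section \ref{S:iso}). The reason is that an anisotropic stress would make the vortex density solve a heat equation that runs backward in one direction. Then we find a mesoscopic scale at which almost all the vorticity lies in space-time cells that contain a bounded number of lines (Section \ref{S:many}).

\subsubsection{previous work}

The closest result is that of Serfaty \cite{Se}, who derived the Euler equations from the Gross-Pitaevsky equation, in 2 and 3 dimensions, when $|\log\ep|\ll N\ll1/\ep$. In that regime the energy of the vortex cores is negligible and the tension disappears. She lists the square-root loss of Remark \ref{rem:ellipse} among the obstacles to mean-field limits. Theorem \ref{thm:main} covers the remaining range $1\ll N\lesssim|\log\ep|$. For very dilute planar vortices, see Jerrard and Spirn \cite{JSp}.

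For a bounded number of filaments there are results on circular, coaxial and nearly parallel configurations \cite{J02,JSm18,JSm21}. Recently del Pino, Juneman, Musso and Wei \cite{dPJMW} constructed particular solutions with one filament that follows any given smooth embedded binormal flow. The existence results for the HVBK equations that we know of concern either 2d flows, where the tension vanishes \cite{JT}, or the system with the tension removed \cite{Jay}.

We use several ideas of others. The relative energy of Section \ref{S:stab} adds the functional introduced by Jerrard and Smets \cite{JSm15} for the binormal flow to the usual one for the Euler equations \cite{BDS,Se}. Identifying the density of a measure by blowing up a linear equation is in the spirit of \cite{AS,DR}. The grid construction of Lemma \ref{lem:grid} comes from \cite{ABO,BJOS1}, and as in \cite{BJOS1} we separate the vortices from the mean flow by confining them to a set of small volume. Lemma \ref{lem:BS} is a form of Chemin's striated regularity \cite{Ch}.

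\section{background and notation}

An inequality or inclusion between measures refers to their densities with respect to a common dominating measure. We identify $1$-currents with vector-valued measures. When $A=0$ we write $ju$ and $e_\ep(u)$.

\subsection{a cone of matrices}

Let $\calC$ be the closed convex cone of symmetric $3\times3$ matrices with $\|Q\|\le\tr Q$. It contains the positive semidefinite matrices, and \eqref{key} says that $R_t-L_\xi\bar\omega_t\in\calC$. Note that
\[
Q\in\calC\iff M:Q\ge0\ \mbox{ for all }M\in\calM:=\{\Id\pm n\otimes n:\ n\in S^2\},
\]
and that the elements of $\calM$ are positive semidefinite.

\begin{lemma}\label{lem:alg}
Let $\sigma\in S^2$, and let $T$ be a symmetric matrix such that
\begin{equation}\label{prodpt}
Tp\cdot p+Tq\cdot q\ge(p\times q)\cdot\sigma\qquad\mbox{for all }p,q\in\R^3 .
\end{equation}
Assume that $Tp\cdot q=0$ whenever $p,q,\sigma$ are orthonormal. Then $T-L_\xi\sigma\in\calC$ for every $\xi\in S^2$.
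\end{lemma}

\begin{proof}
The last assumption means that the quadratic form of $T$ is a multiple of the identity on $\sigma^\perp$. Choose a positive orthonormal basis with $e_3=\sigma$ and $T_{23}=0$. The matrix $Q=T-\Sigma(\sigma)$ has $Q_{12}=Q_{23}=0$, $Q_{11}=Q_{22}=:a$, $Q_{13}=:c$ and $Q_{33}=:d$. Taking $p=e_1+se_3$ and $q=e_2$ in \eqref{prodpt} gives $2a+2sc+s^2d\ge0$ for all $s$. Hence $a,d\ge0$ and $c^2\le2ad$, so that
\[
\|Q\|^2\le2a^2+2c^2+d^2\le(2a+d)^2 .
\]
Thus $Q\in\calC$. Next, if $n$ is a unit vector parallel to $\sigma-\xi$, then
\[
\Sigma(\sigma)-L_\xi\sigma=\tfrac12(1-\xi\cdot\sigma)(\Id+\xi\otimes\xi-2n\otimes n).
\]
The last matrix has trace $2$ and eigenvalues in $[-1,2]$, so it also belongs to $\calC$.
\end{proof}

\subsection{conservation laws}

Let $u$ solve \eqref{GP} in an open cylinder and be weakly continuous in $H^1$. Here $\ell>0$ may be any constant and $A$ any linear field. Then, as distributions,
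\begin{gather}
\ell\,\partial_t|u|^2+\dv j_Au=0,\label{mass}\\
\ell\,\partial_tj_Au+\dv(\nabla_Au\otimes\nabla_Au)+\curl A\times j_Au+\nabla P=0\label{mom}
\end{gather}
for a gauge-invariant distribution $P$. For smooth $u$ these follow by taking the scalar product of \eqref{GP} with $iu$ and $\nabla_Au$. In general one first mollifies $u$ in space. This is legitimate because the cubic term and the terms containing $A$ lie in $L^2_{loc}$.

The vorticity of $u$ is
\begin{equation}\label{muA}
\mu_Au:=\curl(j_Au+A)=\curl ju+\curl\big((1-|u|^2)A\big).
\end{equation}
We also use the truncated current $\tilde\jmath=j_Au/\max(1,|u|)$, which satisfies
\begin{equation}\label{trunc}
\tilde\jmath\otimes\tilde\jmath\le\nabla_Au\otimes\nabla_Au,\qquad|j_Au-\tilde\jmath|\le C\ep\,e_{\ep,A}(u).
\end{equation}

\subsection{static estimates}

We quote three facts.

\smallskip\noindent
{\bf (F1)} (\cite{JS,ABO}; see \cite[Theorem 1]{BJOS1}.) Let $B\subset\R^3$ be a ball, let $\ep_k\to0$, and assume $\int_Be_{\ep_k}(u_k)\le C|\log\ep_k|$. Then along a subsequence, $\curl ju_k$ converges in the norm of $C^1_c(B)^*$ to a measure $\mu$. This measure is $2\pi$ times an integer multiplicity rectifiable $1$-current, and $|\mu|(B)\le2\liminf|\log\ep_k|^{-1}\int_Be_{\ep_k}(u_k)$.

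\smallskip\noindent
{\bf (F2)} (The product estimate, \cite[Theorem 1]{SS04}.) Along the same subsequence, for $p,q\in\R^3$ and $0\le\varphi\in C_c(B)$,
\[
\liminf_{k\to\infty}\frac1{|\log\ep_k|}\int\varphi\,\big(|p\cdot\nabla u_k|^2+|q\cdot\nabla u_k|^2\big)\ge\int\varphi\,(p\times q)\cdot d\mu .
\]

\smallskip\noindent
{\bf (F3)} (A consequence of the ball construction of Jerrard and Sandier; see \cite[Theorem 4.1]{SSbook}.) Let $u$ be Lipschitz on $[-2,2]^2$, with $|u|\ge\frac12$ outside $(-1,1)^2$ and $\int e_\ep(u)\le\ep^{-3/4}$. If $\ep$ is small, the degree $d$ of $u$ on the boundary satisfies $|d|\le C|\log\ep|^{-1}\int e_\ep(u)$.

\smallskip
We also need a polygonal approximation of the vorticity whose error is a power of $\ep$.

\begin{lemma}\label{lem:grid}
Let $U'\Subset U\subset\R^3$ be open, let $\ep$ be small, and let $u\in H^1(U)$ satisfy $E:=\int_Ue_\ep(u)\le\ell^3$. Then there is a finite sum $\Gamma$ of oriented segments with integer multiplicities, without boundary in $U'$, such that $|\Gamma|(U')\le CE/\ell$ and
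\[
\Big|\int X\cdot(\curl ju-2\pi\Gamma)\Big|\le\ep^{1/4}\|X\|_{C^1}\qquad\mbox{for all }X\in C^1_c(U').
\]
\end{lemma}

\begin{proof}
By density we may assume that $u$ is smooth. Let $\mu=\curl ju$, so that $|\mu|\le2e_\ep(u)$, and let $h=\ep^{1/3}$. Consider the cubes $Q$ of a grid of side $h$ that meet $U'$, and their faces $P$. By averaging over translations of the grid we can arrange that
\[
\sum_P\Big(h\int_Pe_\ep(u)+h^2\int_{\partial P}e_\ep(u)\Big)\le CE .
\]
The energy on each edge is then $o(1/\ep)$, which forces $|u|\ge\frac12$ there. Let $d_P$ be the degree of $u$ on $\partial P$. Extend $u|_P$ to the doubled square so that it is constant along rays outside $P$. After rescaling, (F3) applies with $2\ep/h$ in place of $\ep$, and gives
\[
|d_P|\le\frac C\ell\Big(\int_Pe_\ep(u)+h\int_{\partial P}e_\ep(u)\Big).
\]
Let $\Gamma$ be the sum over $P$ of the segments joining the centers of the two cubes adjacent to $P$, with multiplicity $d_P$. Its mass is at most $CE/\ell$. It has no boundary in $U'$, because the degrees on the faces of a cube add up to zero.

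Define $\Gamma'$ in the same way, with multiplicities $q_P=\int_P\mu\cdot n=\int_{\partial P}ju$. Since $|q_P-2\pi d_P|\le C\ep\int_{\partial P}e_\ep(u)$, the mass of $\Gamma'-2\pi\Gamma$ is at most $C\ep E/h$. Let $x_Q$ and $x_P$ denote centers, and $n$ the outer normal. Since $\dv\mu=0$,
\[
\int_Q\mu-\Gamma'(Q)=\sum_{P\subset\partial Q}\int_P(x-x_P)\,\mu\cdot n .
\]
Each face contributes with opposite signs to its two cubes. Therefore
\[
\Big|\sum_QX(x_Q)\cdot\Big(\int_Q\mu-\Gamma'(Q)\Big)\Big|\le Ch^2\|\nabla X\|_\infty\sum_P\int_P|\mu|\le ChE\|\nabla X\|_\infty .
\]
Replacing $X(x_Q)$ by $X$ on each cube costs at most the same amount, since $\mu$ and $\Gamma'$ have mass at most $CE$. The total error is $O(\ep^{1/3}\ell^3)\|X\|_{C^1}$.
\end{proof}

\section{the stress carried by vortex lines}

\subsection{isotropy of the cores}\label{S:iso}

Our first statement is purely about measures.

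\begin{proposition}\label{prop:iso}
Let $B\subset\R^3$ be a ball. Let $\mu=\mu_t\,dt$ be a finite vector-valued measure on $B\times(-1,1)$ such that $\mu_t/2\pi$ is an integer multiplicity rectifiable $1$-current for a.e. $t$. Let $T$ be a finite symmetric matrix-valued measure such that
\begin{equation}\label{vorteq}
\partial_t\mu+\curl\dv T=0 .
\end{equation}
Write $m=|\mu|$, $\mu=\sigma m$, and $T=T^am+T^s$ with $T^s\perp m$. Then at $m$-a.e. point, $T^ap\cdot q=0$ whenever $p,q,\sigma$ are orthonormal.
\end{proposition}

\begin{proof}
{\bf Step 1}. We first choose good points. Let $P_r(x,t)=B_r(x)\times(t-r^2,t+r^2)$. These are the balls of a metric on $\R^4$, and we write $\calP^3$ for its $3$-dimensional Hausdorff measure. If $\varsigma\ge0$ is a finite measure, the density theorem in metric spaces \cite[2.10.19]{Fed} says that
\[
\limsup_{r\to0}r^{-3}\varsigma(P_r(z))
\]
is finite for $\calP^3$-a.e. $z$, and is zero for $\calP^3$-a.e. $z$ in any $\varsigma$-null Borel set.

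If $F$ is covered by cylinders $P_{r_i}$, then the integral in $t$ of the $1$-dimensional Hausdorff content of the slice $F_t$ is at most $4\sum r_i^3$. So $\calP^3(F)=0$ implies $\calH^1(F_t)=0$ for a.e. $t$, and hence $m(F)=0$. The two density statements therefore hold $m$-a.e.

It follows that for $m$-a.e. $z_0=(x_0,t_0)$, with $\sigma_0=\sigma(z_0)$ and $T_0=T^a(z_0)$,
\begin{equation}\label{Leb}
m(P_r(z_0))=O(r^3),\qquad\big(|\mu-\sigma_0m|+|T-T_0m|\big)(P_r(z_0))=o(r^3).
\end{equation}
To see the second estimate, fix $k$, and split $m$-almost all of the domain into countably many $|T^s|$-null Borel sets $F$ on which $f=(\sigma,T^a)$ oscillates by less than $1/k$. Then apply the density theorem to $(1+|f|)\chara_{F^c}\,m+|T^s|$ on each $F$, and let $k\to\infty$.

By testing \eqref{vorteq} with a countable dense family of fields, we find a set $G$ of times, of full measure, such that
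\begin{equation}\label{slices}
\int X\cdot d\mu_{t_2}-\int X\cdot d\mu_{t_1}=\int_{B\times(t_1,t_2)}\nabla\curl X:dT
\end{equation}
for all $t_1<t_2$ in $G$ and all $X\in C_c^\infty(B)$. For $m$-a.e. $z_0$ we have $t_0\in G$, and by rectifiability $\mu_{t_0}$ has at $x_0$ a tangent line with direction $\sigma_0$ and multiplicity $\theta_0>0$. Fix such a point. Choose any positive orthonormal coordinates with $z_0=0$ and $\sigma_0=e_3$. We must show that $(T_0)_{12}=0$.

{\bf Step 2}. We now blow up. Let $m^r,\mu^r,T^r$ be $r^{-3}$ times the images of $m,\mu,T$ under $(x,t)\mapsto(x/r,t/r^2)$. They again satisfy \eqref{slices}. By \eqref{Leb}, along a sequence $r\to0$,
\[
m^r\rightharpoonup\nu\ge0,\qquad\mu^r\rightharpoonup e_3\nu,\qquad T^r\rightharpoonup T_0\nu .
\]
For $\psi\in C_c^\infty(\R^3)$ let
\begin{multline*}
\mathcal A\psi=\nabla\curl(\psi e_3):T_0=\big((T_0)_{11}-(T_0)_{22}\big)\partial_{12}\psi+(T_0)_{12}(\partial_{22}\psi-\partial_{11}\psi)\\
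+(T_0)_{13}\partial_{23}\psi-(T_0)_{23}\partial_{13}\psi .
\end{multline*}
We have $\int\psi e_3\cdot d\mu_0^r\to\theta_0\int_{\R e_3}\psi$. By \eqref{slices}, $\int\psi e_3\cdot d\mu^r_t$ is then bounded uniformly in $r$ and a.e. $|t|<1$. Hence $\nu=\nu_t\,dt$ for $|t|<1$, where the $\nu_t\ge0$ are locally bounded, uniformly in $t$. In particular $\nu$ gives no mass to time slices, and we can pass to the limit in \eqref{slices}:
\[
\int\psi\,d\nu_t=\theta_0\int_{\R e_3}\psi+\int_0^t\!\!\int\mathcal A\psi\,d\nu_s\,ds\qquad\mbox{for a.e. }|t|<1 .
\]
Applying this identity also to $\mathcal A\psi$, we obtain
\[
\int\psi\,d\nu_t=\theta_0\int_{\R e_3}\psi+t\,\theta_0\int_{\R e_3}\mathcal A\psi+O(t^2).
\]

{\bf Step 3}. Take $\psi=x_2^2\chi$, where $\chi\ge0$ and $\int_{\R e_3}\chi=1$. On the axis, $\psi=0$ and $\mathcal A\psi=2(T_0)_{12}\chi$. Since $\nu_t\ge0$, we find that $0\le2t\,\theta_0(T_0)_{12}+O(t^2)$ for a.e. small $t$ of either sign. Therefore $(T_0)_{12}=0$.
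\end{proof}

\subsection{a bounded number of lines}

From now on we fix nonnegative functions $\zeta_0\in C_c^\infty(B_1)$ and $\zeta_1\in C_c^\infty(-1,1)$ of integral $1$, and we set $\zeta(x,t)=\zeta_0(x)\zeta_1(t)$.

\begin{proposition}\label{prop:cell}
Let $\ep_k\to0$, let $1\le\ell_k/|\log\ep_k|\le2$, and let $A_k=\frac12\beta_k\times x$ with $|\beta_k|\le1$. Let $u_k$ be weakly continuous in $H^1(B_2)$ and solve \eqref{GP} in $B_2\times(-1,1)$ with parameters $(\ep_k,\ell_k,A_k)$. Assume that $\iint e_{\ep_k,A_k}(u_k)\le C\ell_k$. Then for all $M\in\calM$ and $\xi\in S^2$,
\[
\liminf_{k\to\infty}\iint\zeta\,M:\Big(\frac{\nabla_{A_k}u_k\otimes\nabla_{A_k}u_k}{|\log\ep_k|}-L_\xi\,\mu_{A_k}u_k\Big)\ge0 .
\]
\end{proposition}

\begin{proof}
Write $T_k$ for the first matrix, $\mu_k=\mu_{A_k}u_k$, and $E_k(t)=|\log\ep_k|^{-1}\int_{B_2}e_{\ep_k,A_k}(u_k(t))$. We may pass to subsequences, so we assume that $T_k\rightharpoonup T\ge0$ and $\ell_k/|\log\ep_k|\to\kappa\in[1,2]$. Since the $A_k$ are bounded, they contribute only negligible terms to $T_k$, $\mu_k$ and $E_k$ along any sequence of times at which $E_k$ is bounded. So (F1) and (F2) apply along such sequences.

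Let $X\in C_c^2(B_2)$. By \eqref{mom}, the function $t\mapsto\int X\cdot\mu_k(t)$ has total variation at most $C\|X\|_{C^2}$. By (F1) it is bounded by $C\|X\|_{C^1}$ at a time $t_k$ where $E_k(t_k)\le C$. By Helly's theorem and a diagonal argument, we may assume that $\mu_k(t)$ converges boundedly to a distribution $\mu_t$ for every $t$.

By Fatou's lemma, $\liminf_kE_k(t)$ is integrable in $t$. Hence, by (F1), $\mu_t/2\pi$ is integer multiplicity rectifiable for a.e. $t$, and $\mu=\mu_t\,dt$ is a finite measure. The Coriolis term in \eqref{mom} is $O(\ell_k^{1/2})$ in $L^1$. So in the limit $\partial_t\mu+\curl\dv(T/\kappa)=0$, and Proposition \ref{prop:iso} applies.

Next, let $0\le\varphi\in C_c(B_2\times(-1,1))$ and $\gamma>0$. By (F2), for a.e. $t$,
\[
\liminf_{k\to\infty}\Big(\gamma E_k(t)+\int\varphi\,(T_kp\cdot p+T_kq\cdot q)\,dx\Big)\ge\int\varphi\,(p\times q)\cdot d\mu_t .
\]
We integrate in $t$, use Fatou's lemma, and let $\gamma\to0$. This shows that $(T^a,\sigma)$ satisfies \eqref{prodpt} at $|\mu|$-a.e. point. By Lemma \ref{lem:alg}, and since $T^s\ge0$, we conclude that $T-L_\xi\mu\in\calC$. This proves the proposition.
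\end{proof}

\subsection{many lines}\label{S:many}

The next result is local and uses no boundary conditions.

\begin{proposition}\label{prop:many}
Let $U\subset\R^3$ be bounded and open, and let $1\le N\le C\ell$. Let $u_\ep$ be weakly continuous from $[0,t_*]$ to $H^1(U)$, solve \eqref{GP}, and satisfy $\sup_t\int_Ue_{\ep,A}(u_\ep)\le CN\ell$. Then for all $K>0$, $M\in\calM$, $\xi\in S^2$ and $0\le\varphi\in C_c^\infty(U\times(0,t_*))$,
\[
\liminf_{\ep\to0}\iint\varphi\,M:\big(\chara_{\{\tr T_\ep>K\}}T_\ep-L_\xi\,\omega_\ep\big)\ge0 .
\]
\end{proposition}

\begin{proof}
Let $Y\in\R^3$ be the vector such that $Y\cdot y=M:L_\xi y$ for all $y$, and let $\mu=\mu_Au_\ep=N\omega_\ep$. Fix $0<\delta<1/40$ and $\Lambda>1$. The constants $C$ below do not depend on $\ep$, $\delta$ or $\Lambda$, and $o(1)$ refers to $\ep\to0$ with $\delta,\Lambda$ fixed.

{\bf Step 1}. Choose $U'\Subset U$ with $\supp\varphi\subset U'\times(0,t_*)$. Since $|A|\le CN$ in $U$, we also have $\int_Ue_\ep(u_\ep)\le CN\ell$. By Lemma \ref{lem:grid} and \eqref{muA}, there are integer polygonal currents $\Gamma_t$, without boundary in $U'$, such that
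\begin{equation}\label{Gamma}
|\Gamma_t|(U')\le CN,\qquad\Big|\int X\cdot(\mu(t)-2\pi\Gamma_t)\Big|\le2\ep^{1/4}\|X\|_{C^2}\quad\mbox{for }X\in C_c^2(U').
\end{equation}
The map $t\mapsto\mu(t)$ is continuous in the norm of $C^2_c(U')^*$, so we may take $\Gamma_t$ piecewise constant in $t$.

Let $r\in[\ep^{2\delta},\ep^\delta]$. For $z=(x,t)\in\supp\varphi$ and a function or measure $g$, define
\begin{align*}
\av g(z)&=\frac1{r^3}\iint\zeta\Big(\frac{x'-x}r,\frac{t'-t}{r^2}\Big)g(x',t'),\\
D(z)&=\frac1{r^3}\int_{t-r^2}^{t+r^2}\Big(\frac1\ell\int_{B_{2r}(x)}e_{\ep,A}(u_\ep(t'))+|\Gamma_{t'}|(B_{2r}(x))\Big)dt' .
\end{align*}
Thus $D(z)$ measures the energy of the cell at $z$ in units of one vortex line. We equip $\supp\varphi$ with the measure $dm=dz/(Nr^2)$. By Fubini's theorem,
\begin{equation}\label{fubini}
\int D\,dm\le C,\qquad\int f\av g\,dm=\frac1N\iint f_r\,g,
\end{equation}
where $f$ is any bounded function on $\supp\varphi$ and $f_r$ is its mollification by $\zeta$ at the scales $(r,r^2)$. Since $\varphi_r\to\varphi$ in $C^2$, it follows from \eqref{Gamma} that
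\begin{equation}\label{split}
\iint\varphi\,Y\cdot\omega_\ep=\int\varphi\,Y\cdot\av\mu\,dm+o(1).
\end{equation}
We will split the last integral according to the size of $D$.

We will also use the rescaled map
\[
\hat u(y,s)=e^{-irA(x)\cdot y}\,u_\ep(x+ry,t+r^2s).
\]
It solves \eqref{GP} in $B_2\times(-1,1)$ with parameters $(\ep/r,\ell,r^2A)$, and its space-time energy is at most $\ell D(z)$. Its vorticity $\hat\mu$ satisfies $\iint\zeta\hat\mu=\av\mu(z)$, and the stress scales in the same way.

{\bf Step 2}. We choose $r$ so that crowded cells carry little vorticity. Extend $\tilde\jmath$ by zero outside $U\times(0,t_*)$. Since $|\hat\zeta_1|\le1$ and $\int_0^\infty r^2|k|^2|\hat\zeta_0(rk)|^2\,\frac{dr}r\le C$ for all $k\in\R^3$, Plancherel's theorem gives
\[
\int_0^\infty\Big(\int|\av{\curl\tilde\jmath}|^2\,dm\Big)\frac{dr}r\le\frac CN\|\tilde\jmath\|_{L^2}^2\le C\ell .
\]
The interval $[\ep^{2\delta},\ep^\delta]$ has measure $\delta\ell$ with respect to $dr/r$. So it contains an $r=r_\ep$, which we now fix, such that
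\[
\int|\av{\curl\tilde\jmath}|^2\,dm\le C/\delta .
\]
By \eqref{trunc}, $|\av\mu-\av{\curl\tilde\jmath}|\le C\ep N\ell r^{-2}+CNr^2=o(1)$ uniformly. Since $m(\{D>\Lambda\})\le C/\Lambda$, the Cauchy-Schwarz inequality yields
\begin{equation}\label{high}
\int_{\{D>\Lambda\}}|\av\mu|\,dm\le\frac C{\sqrt{\delta\Lambda}}+o(1).
\end{equation}

{\bf Step 3}. Next we consider the cells with $D(z)<1/\Lambda$. Let $\hat\Gamma_s$ be the image of $\Gamma_{t+r^2s}$ in the rescaled variables, and set
\[
l(s)=|\hat\Gamma_s|(B_2),\qquad n(s)=2\pi\int\zeta_0\,d\hat\Gamma_s\in\R^3 .
\]
Then $\int_{-1}^1l\le D(z)$ and $|n|\le Cl$. We claim that also $|n|\le Cl^2$. This is clear if $l\ge1$. In $B_2$, the current $\hat\Gamma_s$ is a sum of polygonal paths of total length $l$, each of which is closed or ends on $\partial B_2$. If $l<1$, those that meet $B_1$ are closed. The claim follows, since $|\oint\zeta_0\,dy|\le\|\nabla\zeta_0\|_\infty(\mbox{length})^2$ on a closed path.

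By \eqref{mom} for $\hat u$, the function $s\mapsto\int\zeta_0\,\hat\mu(s)$ oscillates by at most $CD(z)+o(1)$. By \eqref{Gamma}, it differs from $n(s)$ by at most $C\ep^{1/4}r^{-3}$. Hence $\sup|n|\le C/\Lambda$ for small $\ep$, and so
\[
|n(s)|\le(\sup|n|)^{1/2}\,(Cl(s)^2)^{1/2}\le C\Lambda^{-1/2}\,l(s).
\]
Therefore $|\av\mu(z)|\le C\Lambda^{-1/2}D(z)+C\ep^{1/4}r^{-3}$. The total mass of $m$ is at most $Cr^{-2}$, and $\ep^{1/4}r^{-5}\to0$. Thus
\begin{equation}\label{low}
\int_{\{D<1/\Lambda\}}|\av\mu|\,dm\le\frac C{\sqrt\Lambda}+o(1).
\end{equation}

{\bf Step 4}. It remains to consider $F=\{1/\Lambda\le D\le\Lambda\}$. Proposition \ref{prop:cell} applies to the maps $\hat u$ along any sequence $\ep\to0$ and any sequence of points of $F$. Since $\log(r/\ep)\ge(1-2\delta)\ell$ and $M\ge0$, it gives
\[
Y\cdot\av\mu\le\frac N{1-2\delta}\av{M:T_\ep}+o(1)\qquad\mbox{uniformly on }F .
\]
By \eqref{fubini} we have $m(F)\le C\Lambda$, and therefore
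\[
\int_F\varphi\,Y\cdot\av\mu\,dm\le\frac1{1-2\delta}\iint(\varphi\chara_F)_r\,M:T_\ep+o(1).
\]
Now $0\le(\varphi\chara_F)_r\le\varphi_r$, and $\iint(\varphi\chara_F)_r\le C\Lambda Nr^2\to0$. So the set $\{\tr T_\ep\le K\}$ contributes $o(1)$ to the last integral. Combining this with \eqref{split}, \eqref{high} and \eqref{low}, we find that
\[
\iint\varphi\,Y\cdot\omega_\ep\le\iint_{\{\tr T_\ep>K\}}\varphi\,M:T_\ep+C\delta+\frac C{\sqrt{\delta\Lambda}}+o(1).
\]
We conclude by letting $\ep\to0$, then $\Lambda\to\infty$, and finally $\delta\to0$.
\end{proof}

\section{vortex density dynamics}

\subsection{generalized solutions}

\begin{proof}[Proof of Theorem \ref{thm:global}]
{\bf Step 1}. Uniformly in $t$, the stress $T_\ep$ is bounded in $L^1$, $u_\ep$ is bounded in $L^4$, and hence $(N/\ell)^{1/2}v_\ep$ is bounded in $L^{4/3}$. By \eqref{mom}, for smooth divergence-free $Z$,
\begin{equation}\label{weakep}
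\int Z\cdot v_\ep\,\Big|_0^t=\int_0^t\!\!\int\partial_tZ\cdot v_\ep+\nabla Z:T_\ep-\frac N\ell Z\cdot(b\times v_\ep).
\end{equation}
Taking $Z=\curl X$, we see that $t\mapsto\int X\cdot\omega_\ep(t)$ is Lipschitz with constant $C\|X\|_{C^2}$. By \eqref{Gamma} and a partition of unity, it is bounded by $C\|X\|_\infty+o(1)\|X\|_{C^2}$. So along a subsequence, $\omega_\ep(t)$ converges to a bounded measure $\bar\omega_t$, as stated in (i).

If $\lambda=1$, the same argument shows that the divergence-free part of $v_\ep(t)$ converges to some $\bar v(t)$, which is bounded in $L^2$ by \eqref{trunc}. By \eqref{mass}, $\dv v_\ep\to0$ as a distribution in space-time. Hence $v_\ep\rightharpoonup\bar v$ in space-time.

If $\lambda=0$, we define $\bar v(t)\in L^1$ to be the divergence-free field of mean zero with $\curl\bar v(t)=\bar\omega_t-b$. In this case the last term of \eqref{weakep} tends to zero. Also, \eqref{weak} is trivial when $Z$ is constant in space, so it needs to be checked only for $Z=\curl X$.

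We may assume that $T_\ep\rightharpoonup T=T_t\,dt$, with $\frac12\int\tr T_t\le E_0$. Set $R=T-\lambda\bar v\otimes\bar v$. Then \eqref{weak} follows from \eqref{weakep} and approximation of $Z$, and the energy inequality in (iii) holds.

{\bf Step 2}. We may also assume that for every integer $K$, the measures $\chara_{\{\tr T_\ep>K\}}T_\ep$ have a weak limit. As $K\to\infty$ these limits decrease to a measure $R^c\ge0$. By Proposition \ref{prop:many},
\begin{equation}\label{Rc}
R^c-L_\xi\,\bar\omega\in\calC\qquad\mbox{for all }\xi\in S^2 .
\end{equation}
By separability and continuity, the exceptional null set can be chosen independent of $\xi$. So $\xi$ may be replaced by any Borel field of unit vectors. To obtain $R\ge0$ and \eqref{key}, it remains to prove that $R\ge R^c$. This is obvious if $\lambda=0$.

{\bf Step 3}. Let $\lambda=1$, and work on $\T^3\times(0,t)$. Set $g_\ep=\tilde\jmath/\sqrt{N\ell}$ and $g_\ep^K=\chara_{\{\tr T_\ep\le K\}}g_\ep$. By \eqref{trunc} these are bounded in $L^2$, and $\|g_\ep^K-v_\ep\|_{L^1}\le CK^{-1/2}+o(1)$. Hence $g_\ep^K\rightharpoonup\bar v$ in $L^2$ if we let first $\ep\to0$ and then $K\to\infty$. Moreover
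\[
0\le(g^K_\ep-\bar v)\otimes(g^K_\ep-\bar v)\le\chara_{\{\tr T_\ep\le K\}}T_\ep-g_\ep^K\otimes\bar v-\bar v\otimes g^K_\ep+\bar v\otimes\bar v .
\]
In the same iterated limit, the right-hand side tends to $R-R^c$. Thus $R\ge R^c$. Taking traces, we also obtain
\begin{equation}\label{strong}
\limsup_{\ep\to0}\|v_\ep-\bar v\|_{L^1(\T^3\times(0,t))}^2\le t\int_0^t\!\!\int\tr(R-R^c),
\end{equation}
which we will use below.
\end{proof}

\subsection{stability of regular solutions}\label{S:stab}

Along a regular solution $H$ is constant. Indeed, $|\omega|=\tau\cdot\omega$ and $\partial_t\tau\cdot\omega=0$, so that
\[
\frac d{dt}H(v)=\int V\cdot\partial_tv=-\int V\cdot(\omega\times V)=0 .
\]

\begin{proposition}\label{prop:stab}
Let $(v,\tau)$ be a regular solution on $[0,t_*]$, and let $(\bar v,R,E_0)$ be as in Theorem \ref{thm:global}. Set
\[
w=\bar v-v,\qquad Q=R-L_\tau\bar\omega,\qquad\calE(t)=E_0-H(v(t))-\int V(t)\cdot w(t).
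\]
Then for a.e. $t\in[0,t_*]$,
\[
\frac12\int\lambda|w(t)|^2+\|Q_t\|\ \le\ \calE(t)\ \le\ \calE(0)\exp\Big(6\int_0^t\sup_x\|S\|\Big).
\]
\end{proposition}

\begin{proof}
{\bf Step 1}. Since $\curl w=\bar\omega-\omega$,
\[
H(v)+\int V\cdot w=\frac12\int\lambda|\bar v|^2-\lambda|w|^2+\tau\cdot\bar\omega .
\]
The energy inequality therefore gives
\begin{equation}\label{coercive}
\calE(t)\ge\frac12\int\lambda|w|^2+\tr Q_t .
\end{equation}
By \eqref{key}, $Q_t\in\calC$. This proves the first inequality.

{\bf Step 2}. The regular solution satisfies \eqref{weak} with $\Sigma(\omega)=L_\tau\omega$ in place of $R$. We subtract the two identities, with $Z=V$. Since $R-L_\tau\omega=Q+L_\tau\curl w$, we obtain
\[
\calE(0)-\calE(t)=\int_0^t\!\!\int S:(\lambda w\otimes w+Q)+\int_0^t(I_1+\lambda I_2),
\]
where
\[
I_1=\int\tfrac12\partial_t\tau\cdot\curl w+S:L_\tau\curl w,\qquad I_2=\int(\partial_tv+2Sv+b\times V)\cdot w .
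\]
We claim that $I_1+\lambda I_2=0$. We use the identity, valid for every field $W$,
\begin{equation}\label{cartan}
\curl W\times V+\nabla(W\cdot V)=V\cdot\nabla W-W\cdot\nabla V+2SW .
\end{equation}
With $W=\tau$, it turns \eqref{taueq} into
\[
\partial_t\tau+(S\tau\cdot\tau)\tau-2S\tau=-\curl\tau\times V-\nabla(\tau\cdot V)=2\lambda\,v\times V-\nabla(\tau\cdot V).
\]
Since $\tr S=0$, we have $2S:L_\tau y=\big((S\tau\cdot\tau)\tau-2S\tau\big)\cdot y$. Hence
\[
I_1=\lambda\int(v\times V)\cdot\curl w=\lambda\int(V\cdot\nabla v-v\cdot\nabla V)\cdot w .
\]
Now \eqref{cartan} with $W=v$ gives $I_1+\lambda I_2=\lambda\int(\partial_tv+\omega\times V)\cdot w$. This vanishes by \eqref{HVBK}, because $\dv w=0$.

{\bf Step 3}. For any $Q'\in\calC$ we have $|S:Q'|\le3\|S\|\tr Q'$. We apply this to $Q'=\lambda w\otimes w+Q$. Together with \eqref{coercive}, it gives $\calE(t)\le\calE(0)+6\int_0^t\sup_x\|S\|\,\calE$, and Gronwall's lemma completes the proof.
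\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It suffices to prove the conclusions along any subsequence furnished by Theorem \ref{thm:global}. By \eqref{prepared}, $\bar\omega_0=\omega(0)$, $\int V(0)\cdot w(0)=0$ and $\calE(0)\le0$. Proposition \ref{prop:stab} then shows that $\lambda w=0$ and $R=L_\tau\bar\omega$.

If $\lambda=1$, this means that $\bar v=v$, for every $t$ by weak continuity, and that \eqref{stresslimit} holds. By \eqref{Rc}, $\tr R^c\ge\tau\cdot\omega=\tr R$. So \eqref{strong} gives the strong convergence of $v_\ep$.

Now let $\lambda=0$. By \eqref{key}, $\tau\cdot\bar\omega=\tr R\ge|\bar\omega|$. Hence $\bar\omega=\tau|\bar\omega|$ and $R=\frac12(|\bar\omega|\,\Id-\tau\otimes\bar\omega)$. Since $\dv\bar\omega=0$, for divergence-free $Z$ we get
\[
\int\nabla Z:R=\frac12\int Z\cdot(\bar\omega\cdot\nabla\tau)=\int Z\cdot(V\times\bar\omega).
\]
So $\bar\omega$ solves the linear equation $\partial_t\bar\omega=\curl(V\times\bar\omega)$, as does $\omega$. If $X$ is a $1$-form transported by the flow of $V$, then $\partial_tX+\curl X\times V$ is a gradient, and so $\int X\cdot(\bar\omega-\omega)$ is constant in time. It vanishes at $t=0$, and $X$ can be prescribed at any one time. Thus $\bar\omega=\omega$, and \eqref{stresslimit} follows.
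\end{proof}

\section{deformed vortex arrays}

\subsection{existence of regular solutions}

We look for the vortex lines as graphs in the coordinates given by $\Psi$:
\[
\gamma(t,a,s)=\Psi\big(a+\eta(t,a,s),s\big),\qquad\eta\in\R^2,\qquad\eta(0)=0 .
\]
We only consider $\eta$ with $|\nabla_{a,s}\eta|\le\frac12$, so that $\gamma(t)$ is a uniformly bi-Lipschitz diffeomorphism of $\T^3$. Define
\begin{equation}\label{lagr}
\omega\circ\gamma=\frac{\theta\,\gamma_s}{\det\nabla\gamma},\qquad\tau\circ\gamma=\frac{\gamma_s}{|\gamma_s|}.
\end{equation}
Then $\dv\omega=0$ and $\int\omega=b$. Let $v$ be the divergence-free field of mean zero with $\curl v+b=\omega$. We wish to solve
\begin{equation}\label{curves}
(\gamma_t-\lambda v\circ\gamma)\times\gamma_s=\tfrac12\partial_s(\gamma_s/|\gamma_s|).
\end{equation}

This suffices. Indeed, \eqref{curves} says that $(\gamma_t-V\circ\gamma)\times\gamma_s=0$. Differentiating $\int X\cdot\omega=\int X(\gamma)\cdot\gamma_s\,\theta$ then gives $\partial_t\omega=\curl(V\times\omega)$. So $\partial_tv+\omega\times V$ is curl-free. Its mean is $\lambda b\times\int v=0$, so it is a gradient, and \eqref{HVBK} holds. The same transport equation holds for the nonvanishing field defined by \eqref{lagr} with $\theta\equiv1$, and this gives \eqref{taueq}.

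Both sides of \eqref{curves} are orthogonal to $\gamma_s$, so it is enough to equate their scalar products with $\partial_1\Psi$ and $\partial_2\Psi$. For $y\in\T^2$ and $p\in\R^2$ let
\[
\mathsf L(s,y,p)=|\nabla\Psi(y,s)(p,1)|,\qquad Jp=(p_2,-p_1),
\]
and let $G=(G',G_3)=\nabla\Psi(a+\eta,s)^{-1}(v\circ\gamma)$. Since $\det\nabla\Psi=1$, equation \eqref{curves} becomes
\begin{equation}\label{graph}
J\eta_t=\tfrac12(\partial_s\mathsf L_p-\mathsf L_y)+\lambda J(G'-G_3\eta_s),
\end{equation}
where $\mathsf L$ is evaluated at $(s,a+\eta,\eta_s)$. The matrix $\mathsf A=\frac12\mathsf L_{pp}$ is uniformly positive definite. Thus \eqref{graph} is a family of quasilinear Schr\"odinger equations in $s$, coupled through $G$.

A derivative in $t$ or $a$ costs two derivatives in $s$. Accordingly, we assign to $\partial^\alpha=\partial_t^{\alpha_0}\partial_{a_1}^{\alpha_1}\partial_{a_2}^{\alpha_2}\partial_s^{\alpha_3}$ the weight $[\alpha]=2(\alpha_0+\alpha_1+\alpha_2)+\alpha_3$, and at each time we set
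\[
\|f\|_m^2=\sum_{[\alpha]\le m}\|\partial^\alpha f\|_{L^2(\T^3)}^2 .
\]
Sobolev's inequality gives $\|f\|_{L^\infty}\le C\|f\|_4$. For the large $m$ used below, products and compositions are therefore estimated in the usual way, with all factors but one in $L^\infty$. We write $\Theta$ for continuous increasing functions that depend only on $\Psi$, $\theta$ and $m$.

\begin{lemma}\label{lem:BS}
If $m\ge23$ and $\eta$ is smooth, then $\|G\|_m\le\Theta(\|\eta\|_m)$.
\end{lemma}

\begin{proof}
In this proof ``bounded'' means bounded by $\Theta(\|\eta\|_m)$. The norm $\|\gamma-\mathrm{id}\|_m$ is bounded, and it suffices to bound $\|F\|_m$ for $F=v\circ\gamma$. For a field $W$ let
\[
\mathcal DW=\det\nabla\gamma\ \big[(\dv,\curl)(W\circ\gamma^{-1})\big]\circ\gamma .
\]
By Cramer's rule, $\mathcal DW=\mathcal B(\nabla\gamma,\nabla\gamma,\nabla W)$ for a constant trilinear map $\mathcal B$. The div-curl estimate on $\T^3$ and a change of variables give
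\begin{equation}\label{divcurl}
\|W\|_{L^2}\le C\|\mathcal DW\|_{H^{-1}}+C\Big|\int W\det\nabla\gamma\Big| .
\end{equation}
The field $F$ satisfies
\begin{equation}\label{Feq}
\mathcal DF=(0,\ \theta\gamma_s-b\det\nabla\gamma),\qquad\int F\det\nabla\gamma=0 .
\end{equation}

We prove by induction on $[\alpha]\le m$ that $\partial^\alpha F$ is bounded in $L^2$. Note that $\nabla\partial^\beta\gamma$ is bounded in $H^{-1}$ if $[\beta]\le m$, and in $W^{1,\infty}$ if $[\beta]\le m-8$. Since $W^{1,\infty}$ acts on $H^{-1}$ by multiplication, the derivatives of weight at most $m$ of $\theta\gamma_s$ and $\det\nabla\gamma$ are bounded in $H^{-1}$.

The other terms in $\mathcal D\partial^\alpha F$ have the form
\[
\mathcal B(\nabla\partial^{\beta^1}\gamma,\nabla\partial^{\beta^2}\gamma,\nabla\partial^{\beta^3}F),\qquad\beta^1+\beta^2+\beta^3=\alpha,\quad\beta^3\ne\alpha .
\]
If $[\beta^1],[\beta^2]\le m-8$, the first two factors are bounded in $W^{1,\infty}$, and the third is bounded in $H^{-1}$ by induction. Otherwise, say, $[\beta^1]\ge m-7$, so that $[\beta^2],[\beta^3]\le7$ and $[\alpha]\ge16$. By induction $\|F\|_{15}$ is then bounded, so the last two factors are bounded in $W^{1,\infty}$. In both cases the term is bounded in $H^{-1}$.

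Finally, by \eqref{Feq}, $\int\partial^\alpha F\det\nabla\gamma$ is a combination of the integrals $\int\partial^\beta F\,\partial^{\alpha-\beta}\det\nabla\gamma$ with $\beta\ne\alpha$. If $[\alpha-\beta]\le m-8$, the two factors are bounded in $L^2$ and $L^\infty$. Otherwise they are bounded in $W^{1,\infty}$ and $H^{-1}$. Now \eqref{divcurl} completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}{\rm(i)}]
{\bf Step 1}. Let $\Pi$ be the projection onto the Fourier modes in $(a,s)$ of frequency at most $K$. We solve \eqref{graph} with $\Pi$ applied to the right-hand side, and with $\eta=\Pi\eta$ and $\eta(0)=0$. This is a smooth ordinary differential equation as long as $|\nabla\eta|<\frac12$. Fix a large odd integer $n\ge25$. We will bound $\|\eta\|_n$ on a time interval independent of $K$. All constants below are independent of $K$.

The projection $\Pi$ commutes with all derivatives and has norm $1$ on every Sobolev space. By induction on $j$, the equation therefore bounds $\partial_t^j\eta(0)$ in every Sobolev space. In particular $\|\eta\|_n\le C$ at $t=0$.

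{\bf Step 2}. Let $[\alpha]=n-2$. Applying $\partial^\alpha$ to the equation and using Lemma \ref{lem:BS}, we get
\[
J\partial_t\partial^\alpha\eta=\Pi\big[\mathsf A\,\partial_s^2\partial^\alpha\eta+g\big],\qquad\|g\|_{L^2}\le\Theta(\|\eta\|_{n-1}).
\]
Testing with $\partial_s^2\partial^\alpha\eta$ gives $\|\partial_s^2\partial^\alpha\eta\|_{L^2}\le C\|\partial_t\partial^\alpha\eta\|_{L^2}+\Theta(\|\eta\|_{n-1})$. So in a derivative of weight $n$ we may replace $\partial_s^2$ by $\partial_t$. Since $n$ is odd, exactly one $\partial_s$ remains in the end. Thus
\begin{equation}\label{elliptic}
\|\eta\|_n\le\Theta(\|\eta\|_{n-1})+C\sum_{\alpha\in\mathcal I}\|\partial_s\partial^\alpha\eta\|_{L^2},\qquad\mathcal I=\{\alpha:\ [\alpha]=n-1,\ \alpha_3=0\}.
\end{equation}

{\bf Step 3}. Let $\alpha\in\mathcal I$ and $w=\partial^\alpha\eta$. Then
\begin{equation}\label{weq}
Jw_t=\Pi\big[\partial_s(\mathsf Aw_s)+cJw_s+f\big],\qquad cJ=\tfrac12(\mathsf L_{py}-\mathsf L_{yp})-\lambda G_3J .
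\end{equation}
Here $c$ is a scalar, because $\mathsf L_{py}-\mathsf L_{yp}$ is antisymmetric. Each derivative in $\partial^\alpha$ has weight $2$, so $f$ contains only derivatives of $\eta$ and $G$ of weight at most $n-1$. By Lemma \ref{lem:BS},
\[
\|f\|_{L^2}+\|f_s\|_{L^2}+\|(c,c_s,c_t,\mathsf A_t)\|_{L^\infty}\le\Theta(\|\eta\|_n).
\]
It follows from \eqref{weq} that for every $g$,
\begin{equation}\label{wt}
\Big|\int g\cdot w_t\Big|\le\Theta(\|\eta\|_n)\big(\|g\|_{L^2}+\|g_s\|_{L^2}\big).
\end{equation}
Let $\mathcal Q_\alpha=\int\mathsf Aw_s\cdot w_s-cJw_s\cdot w$. We test \eqref{weq} with $w_t$, which makes the left-hand side vanish. After an integration by parts we find that
\[
\frac d{dt}\mathcal Q_\alpha=\int\mathsf A_tw_s\cdot w_s-c_tJw_s\cdot w+c_sJw_t\cdot w+2f\cdot w_t .
\]
By \eqref{wt}, this is at most $\Theta(\|\eta\|_n)$ in absolute value.

{\bf Step 4}. The same bound holds for $\frac d{dt}\|\partial^\alpha\eta\|_{L^2}^2$ whenever $[\alpha]\le n-1$. This is clear if $[\alpha]\le n-2$. It follows from \eqref{wt} if $\alpha\in\mathcal I$, and from an integration by parts in $s$ if $\alpha_3\ge1$.

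Let $\mathcal Y=\|\eta\|_{n-1}^2+\sum_{\alpha\in\mathcal I}|\mathcal Q_\alpha|$. By \eqref{elliptic}, the positivity of $\mathsf A$, and the bound $|c|\le\Theta(\|\eta\|_{n-1})$, we have $\|\eta\|_n\le\Theta(\mathcal Y)$. Hence $\mathcal Y'\le\Theta(\mathcal Y)$, and $\|\eta\|_n\le C$ on an interval $[0,t_*]$ independent of $K$. Since then $|\nabla\eta|\le Ct$, the condition $|\nabla\eta|<\frac12$ persists if $t_*$ is small.

By the Arzel\`a-Ascoli theorem, a subsequence converges in $C^6$ as $K\to\infty$. The limit solves \eqref{graph}, and the corresponding $(v,\tau)$ is a regular solution.
\end{proof}

\subsection{well-prepared data}

Recovery sequences in bounded domains are constructed in \cite{BJOS1}. For our arrays there is a short direct construction that respects the periodicity conditions.

\begin{proof}[Proof of Theorem \ref{thm:exist}{\rm(ii)}]
{\bf Step 1}. By \eqref{regime}, $n=\frac N{2\pi}\int\theta$ is an integer. Since $\theta$ is bounded, for a small constant $c>0$ and $\rho=cN^{-1/2}$ we can choose $a_1,\dots,a_n\in\T^2$, at mutual distances at least $4\rho$, such that $\frac{2\pi}N\sum\delta_{a_i}\rightharpoonup\theta$. Let $\Gamma_i=\Psi(\{a_i\}\times\T)$. Then
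\[
\frac{2\pi}N\sum_i\operatorname{length}(\Gamma_i)\to\int|\omega_0| .
\]

We work in the coordinates $(y,s)$ given by $\Psi$, in which the metric $g$ has determinant $1$. Let $\chi_i(y)$ be a radial cutoff equal to $1$ on $B_\rho(a_i)$ and supported in $B_{2\rho}(a_i)$, and let $\vartheta_i=\arg(y-a_i)$. Then
\[
d(\chi_i\,d\vartheta_i)=(2\pi\delta_{a_i}-\varrho_i)\,dy_1\wedge dy_2,\qquad|\varrho_i|\le CN,\qquad\int\varrho_i=2\pi .
\]
The functions $\frac1N\sum\varrho_i-\theta$ are uniformly bounded, have mean zero and tend weakly to zero. So they tend to zero in $H^{-1}(\T^2)$, and there is a smooth $1$-form $\kappa$ on $\T^2$ with
\[
d\kappa=\Big(\sum_i\varrho_i-N\theta\Big)dy_1\wedge dy_2,\qquad\|\kappa\|_{L^2}=o(N).
\]

{\bf Step 2}. We now make the cores round. Let $M_i(s)$ be the inverse square root of the $2\times2$ matrix $(g^{kl}(a_i,s))_{k,l\le2}$, and let $z=M_i(s)(y-a_i)$. Let $f_i\in(-\frac\pi2,\frac\pi2)$ be the angle from $y-a_i$ to $z$, and set
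\[
h=\sum_i\big(\chi_i\,d\vartheta_i+d(\chi_if_i)\big).
\]
Then $|h|\le C/|y-a_i|$ on the support of $\chi_i$, so $\|h\|_{L^1}\le CN\rho=o(N)$. For $|y-a_i|<\rho$ we have $h=d\arg z$ and $|h|_g^2=|z|^{-2}+O(|z|^{-1})$. Also $\det M_i^{-1}=g_{33}^{1/2}=|\partial_s\Psi(a_i,s)|$. Hence, if $\phi=\min(1,\min_i|y-a_i|/\ep)$, then
\[
\frac12\int\phi^2|h|_g^2=\pi\log\frac\rho\ep\,\sum_i\operatorname{length}(\Gamma_i)+O(N)=\frac{N\ell}2\int|\omega_0|+o(N\ell).
\]

{\bf Step 3}. We return to Euclidean coordinates and regard $h$ and $\kappa$ as vector fields. The field $j=Nv_0+h+\kappa$ satisfies $\curl(j+A)=2\pi\sum\Gamma_i$, where the lines are extended periodically. So there is an $S^1$-valued map $u_0$ on the complement of the lines in $\R^3$ with $j_Au_0=j$. Since $j$ is periodic,
\[
u_0(x+e_k)=e^{iq_k}e^{iA(e_k)\cdot x}u_0(x)
\]
for constants $|q_k|\le\pi$. Then $u_\ep(0)=\phi\,e^{-iq\cdot x}u_0$ satisfies the periodicity conditions, and $v_\ep(0)=\phi^2(j-q)/N\to v_0$ in $L^1$.

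The potential energy and $\int|\nabla\phi|^2$ are $O(N)$. The cross term $N\int\phi^2v_0\cdot h$ is $o(N^2)$, and the terms containing $\kappa-q$ are $o(N\ell)$ by the Cauchy-Schwarz inequality. Therefore
\[
E_\ep(u_\ep(0))=\frac{N^2}2\int|v_0|^2+\frac{N\ell}2\int|\omega_0|+o(N\ell),
\]
which gives \eqref{prepared}.
\end{proof}

\section{further remarks}\label{S:remarks}

\subsection{vortex waves}

Let $b=\beta e_3$ with $\beta>0$, let $a\in\R$, and let $0\ne k\in2\pi\Z$. The field
\[
v=a\big(\cos(kx_3-\sigma t),\ \sin(kx_3-\sigma t),\ 0\big)
\]
has vorticity $\omega=\beta e_3-kv$, of constant length. It solves \eqref{HVBK} when
\[
\sigma=\lambda\beta+\frac{\beta k^2}{2\sqrt{\beta^2+a^2k^2}} .
\]
The vortex lines are helices, and the data have the form required in Theorem \ref{thm:exist}, with $\theta\equiv\beta$ and $\Psi$ a shear. So Theorem \ref{thm:main} applies on every bounded time interval. For $\lambda=1$ and $a\to0$ the frequency becomes $\beta+\frac12k^2$, which is Hall's dispersion relation for waves on a vortex array \cite{Hall}. The Euler equations account only for the first term.

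\subsection{open questions}

Our argument uses compactness and gives no rate of convergence. After a regular solution breaks down, Theorem \ref{thm:global} continues to apply, but we do not claim that $R=\Sigma(\bar\omega)$. Energy may then pass to short waves on the lines or to sound.

The proof of Theorem \ref{thm:exist}(i) uses the fact that all vortex lines are closed. We do not know whether \eqref{HVBK} has smooth solutions for general smooth data with nonvanishing vorticity. It is suggested in \cite{Jay} that the tension may cause ill-posedness.

Finally, we have treated a homogeneous condensate in a periodic box. For the trapped condensates of \cite{BJOS2}, the Hamiltonian flow of $\mathcal G$ formally transports the vortex lines with velocity $v-\Phi+\frac1{2\rho}\curl(\rho\tau)$, in the notation of that paper. The stress estimate is local, and we expect it to carry over to the region where $\rho>0$. The main new difficulty is that this velocity is in general singular where $\rho$ vanishes.

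\end{document}
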